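\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\abar}{\overline{a}}

\begin{document}

\title[Counting connected essential surfaces]{Non-integer exponents and logarithms in counts of connected essential surfaces in hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed hyperbolic $3$-manifolds, without non-orientable essential surfaces, in which the number of connected essential surfaces of genus at most $g$ has order $g^5 \log g$, or order $g^{s}$ with $6.430 < s < 6.477$. This disproves a conjecture of Dunfield, Garoufalidis, and Rubinstein.
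\end{abstract}

\maketitle

\thispagestyle{empty}

\tableofcontents

\section{Introduction}

A closed hyperbolic $3$-manifold contains finitely many isotopy classes of embedded essential surfaces of each genus \cite{JO84}. Dunfield, Garoufalidis, and Rubinstein \cite{DGR22} showed that, for a broad class of manifolds, the number of possibly disconnected essential surfaces is eventually a quasi-polynomial in the Euler characteristic. Connected surfaces are harder to count. On the basis of extensive computations, and by analogy with Mirzakhani's count of simple closed geodesics \cite{Mir08}, they conjectured that the number of connected essential surfaces of genus at most $g$ is asymptotic to a constant times an integer power of $g$.

Exact counts of connected surfaces have since been obtained for some knot exteriors by Lee \cite{Lee21} and Basilio \cite{Bas22}, and more examples are studied in \cite{Lee26}. See also \cite{LT26} for upper bounds and \cite{Ell26} for an approach to growth rates through measured laminations. To our knowledge the conjecture has remained open. The purpose of this paper is to show that it fails in two ways: the exponent need not be an integer, and the count need not be comparable to any power of $g$.

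Our use of train tracks parallels an idea of Arana-Herrera \cite{Ara22}. He counts square-tiled surfaces by triangulating their cylinder diagrams and passing to the dual train tracks. The objects to be counted become integer points of a prescribed topological type, and area becomes a linear functional. We build $3$-manifolds whose essential surfaces can be recast in the same way, with Euler characteristic in the role of area. The diagrams we can realize include some that are glued by glide reflections, and these are responsible for the new growth rates.

\subsection*{Main result.} All surfaces in $3$-manifolds are embedded. A closed orientable surface is \emph{essential} if each component is $\pi_1$-injective and is neither a sphere nor boundary parallel. As in \cite{DGR22}, a non-orientable surface is essential if the boundary of its regular neighborhood is. Let $a_M(g)$ be the number of isotopy classes of closed, connected, orientable, essential surfaces of genus $g$ in $M$, and let
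\[
\abar_M(g) := \sum_{k \leq g} a_M(k).
\]

\begin{conjecture}\cite[\S 8]{DGR22}
\label{conj:DGR}
Let $M$ be a compact, orientable, irreducible, $\partial$-irreducible, atoroidal, acylindrical $3$-manifold with no closed non-orientable essential surface. Then either $a_M(g) = 0$ for all large $g$, or there is an integer $s$ such that $\abar_M(g)/g^s$ converges to a positive limit.
\end{conjecture}

We write $f_1 \preceq f_2$ if $f_1 \leq C f_2$ for some constant $C > 0$ and all large values of the variable. We write $f_1 \asymp f_2$ if also $f_2 \preceq f_1$. Let $\beta \in (2.430,2.477)$ be Baragar's exponent for the Markoff--Hurwitz equation in four variables \cite{Bar98}; see Theorem \ref{theo:GMR}.

\begin{theorem}
\label{theo:main}
There exist closed, orientable, hyperbolic $3$-manifolds $M$ and $M'$, neither of which contains a closed non-orientable essential surface, such that
\[
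\abar_M(g) \asymp g^5 \log g, \qquad \abar_{M'}(g) \asymp g^{4+\beta}.
\]
In particular, Conjecture \ref{conj:DGR} is false, even if $s$ is allowed to be any real number.
\end{theorem}

\begin{remark}
The exponent $\beta$ is known to govern the growth of one-sided simple closed geodesics on the thrice-punctured projective plane, by work of Huang and Norbury \cite{HN17} and Magee \cite{Mag17}. One-sided curves are the analogues of the surfaces that Conjecture \ref{conj:DGR} excludes. Much of our work goes into producing this exponent while keeping all such surfaces inessential.
\end{remark}

\subsection*{Main ideas of the proof.} Consider a triangulated surface $X$, possibly non-orientable, with a transversely oriented dual train track. We construct a closed hyperbolic $3$-manifold in which every curve or arc $\alpha$ on $X$ determines a closed surface $S(\alpha)$. The manifold is assembled from the two blocks that Agol \cite{Ago03} used to build non-Haken manifolds of large Heegaard genus. As in his paper, Hatcher's theorem on boundary slopes \cite{Hat82} forces every essential surface to be a union of standard pairs of pants and annuli. Our blocks are arranged so that every such union that is essential has the form $S(\alpha)$, and so that $S(\alpha)$ compresses whenever $\alpha$ makes a turn not allowed by the train track. This recasts $\abar_M$ as a count in train track coordinates; see Corollary \ref{cor:recast}. It also rules out non-orientable essential surfaces.

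In \cite{Ara22} the resulting count is evaluated with the methods of Eskin, Mirzakhani, and Mohammadi \cite{EMM22}, and the exponent is a dimension. We use instead two diagrams on which connected curves have density zero. One leads to a harmonic sum and the other to the Arnoux--Rauzy algorithm. Arcs that stop inside these diagrams could outnumber the curves we want to count. We make them negligible by attaching two auxiliary diagrams, in which almost all arcs have their endpoints; see Proposition \ref{prop:comparison}.

\subsection*{Outline of the paper.} In \S 2 we construct the $3$-manifold associated to a train track. In \S 3 we describe its essential surfaces. In \S 4 we choose two train tracks, count the curves they carry, and prove Theorem \ref{theo:main}.

\section{Hyperbolic $3$-manifolds from train tracks}

\subsection*{Outline of this section.} We first fix a class of triangulated surfaces $X$ and recall Agol's blocks. We then build a closed hyperbolic $3$-manifold $M$ from each such $X$ and define the surfaces $S(\alpha) \subseteq M$.

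\subsection*{Train tracks.} Let $X$ be a closed, connected, possibly non-orientable surface obtained from finitely many triangles by gluing sides in pairs. Suppose the edges are oriented so that the boundary of no triangle is an oriented cycle. In each triangle two sides, the \emph{short} sides, then form an oriented path. They meet at the \emph{middle corner}, and the remaining side is the \emph{long} side. We call $X$ a \emph{track triangulation} if there is at least one middle corner at every vertex. Joining the long side of each triangle to its two short sides gives a train track, as in \cite[\S 2]{Ara22}.

Remove a small open disc around each vertex to get a surface $X^\circ$. Each triangle becomes a hexagon with three \emph{edge sides} and three \emph{corner sides}. We consider compact, properly embedded $1$-manifolds $\alpha \subseteq X^\circ$ that meet the hexagons in arcs, up to isotopies preserving the hexagons. We say $\alpha$ is \emph{normal} if each of these arcs joins distinct sides. We say $\alpha$ is \emph{carried} if, in addition, no arc joins two adjacent sides of a hexagon and no arc joins the two short sides. A \emph{carried curve} is a connected carried $1$-manifold; it may be closed or an arc.

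Let $w_e(\alpha)$ be the number of points of $\alpha$ on the edge $e$ and let $|\alpha| := \sum_e w_e(\alpha)$. If $\alpha$ is carried and $H$ is a hexagon with long side $e$ and short sides $e',e''$, then
\begin{equation}
\label{eq:switch}
|w_e(\alpha) - w_{e'}(\alpha) - w_{e''}(\alpha)| \leq \#(\partial \alpha \cap H).
\end{equation}
A carried curve is determined by its weights together with the types of the arcs containing its endpoints. Thus boundedly many carried curves share a given weight vector. An arc from a long side to a short side has a coorientation that agrees with the orientations of both sides. Closed carried curves are therefore two-sided, and all their crossings with edges have the same sign.

\subsection*{Blocks.} Let $T$ be a one-holed torus and $a,b \subseteq T$ be simple closed curves meeting once. An \emph{$S$-block} is a copy of $T \times [0,1]$. Its \emph{annuli} are $\partial T \times [0,1]$ and neighborhoods in its boundary of $a \times \{0\}$ and $b \times \{1\}$. The rest of its boundary consists of two pairs of pants, its \emph{faces}. Each face has one boundary curve on $\partial T \times [0,1]$, its \emph{rim}, and two others, its \emph{feet}.

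An \emph{$A$-block} is defined in the same way from a four-holed sphere and two curves with geometric intersection number two. It has six annuli and four faces. It is homeomorphic to the exterior in $S^3$ of the edge graph of a tetrahedron, with faces corresponding to vertices and annuli to edges. In particular any two faces are joined by exactly one annulus, and all pairs of faces play symmetric roles.

\begin{lemma}
\label{lem:compress}
The following subsurfaces are not $\pi_1$-injective in their block:
\begin{enumerate}
\item the union of the two faces of an $S$-block and the annulus $\partial T \times [0,1]$;
\item the union of three faces of an $A$-block and two of the annuli joining them.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a^* \subseteq T$ be a proper arc that misses $a$ and meets $b$ once. The frontier of a regular neighborhood of $(a^* \times [0,1]) \cup (b \times \{1\})$ is a disc separating $a \times \{0\}$ from $b \times \{1\}$. It compresses the surface in (1). In an $A$-block, two faces and the annulus between them already carry the whole fundamental group, which is free of rank $3$. The group of the surface in (2) is free of rank $4$ and maps onto it.
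\end{proof}

Once its annuli are deleted, each block has a complete hyperbolic metric of finite volume in which the faces are totally geodesic thrice-punctured spheres \cite[proof of Lemma 2.3]{Ago03}. Such spheres are rigid. Hence any orientable manifold obtained from finitely many blocks by gluing all faces in pairs has hyperbolic interior of finite volume.

\subsection*{Corner and edge pieces.} Fix a track triangulation $X$ until the end of \S 3.

To each corner of each triangle we assign a \emph{corner piece}. For a middle corner this is an $S$-block. For any other corner, take curves $a,m \subseteq T$ meeting once, mark $a \times \{0\}$ and $a \times \{1\}$ in $T \times [0,1]$, and remove an open tubular neighborhood of $m \times \{1/2\}$. The result is a union of two $S$-blocks along a face. In both cases the piece has two free faces. We associate them with the two ends of the corner side.

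To each edge $e$ we assign an \emph{edge piece}. Let $V$ be a two-holed torus and $\sigma$ be a curve cutting it into a pair of pants $r$ and a one-holed torus $T_\sigma$. Choose curves $a_0,a_1 \subseteq T_\sigma$ meeting once. For $j = 0,1$ choose a curve $a_j'$ in the four-holed sphere $V \setminus a_j$ with geometric intersection number two with $\sigma$. Then $a_j \cup a_j'$ cuts $V \times \{j\}$ into two pairs of pants $p_1^j,p_2^j$, each containing one component of $\partial V \times \{j\}$. We call that component the rim and the other two boundary curves the feet. The edge piece is $V \times [0,1]$ minus an open tubular neighborhood of $\sigma \times \{1/2\}$. It is the union of three blocks:
\begin{itemize}
\item an $A$-block over $V \setminus a_0$, with curves $a_0',\sigma$ and faces $p_1^0,p_2^0,p_3^0,r$;
\item an $S$-block over $T_\sigma$, with curves $a_0,a_1$ and faces $p_3^0,p_3^1$;
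\item an $A$-block over $V \setminus a_1$, with curves $\sigma,a_1'$ and faces $p_1^1,p_2^1,p_3^1,r$.
\end{itemize}
Here $p_3^j$ is a copy of $T_\sigma \setminus a_j$. Identify $[0,1]$ with $e \cap X^\circ$, and associate the two components of $\partial V$ with the two hexagon sides glued along $e$. The four free faces $p_1^j,p_2^j$ are then associated with the four ends of these two sides.

Each vertex of each hexagon is now associated with one free face of an edge piece and one free face of a corner piece. Orient all pieces and glue these two faces, rim to rim, reversing orientation. We obtain a compact, connected, orientable manifold $M_0$ with hyperbolic interior. Its boundary tori are unions of annuli of blocks, separated by boundary curves of faces. They come in four types.
\begin{enumerate}
\item[(I)] One torus around each curve $m$.
\item[(II)] One torus around each curve $\sigma$. It contains three face boundaries: one of $r$, and the rims of $p_3^0$ and $p_3^1$.
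\item[(III)] One torus for each end $j$ of each edge. It contains six face boundaries. In cyclic order these are the two feet of $p_1^j$, the two feet of $p_2^j$, and the two feet of $p_3^j$. Annuli between feet of the same face belong to $S$-blocks. The other three belong to the $A$-block over $V \setminus a_j$.
\item[(IV)] One torus $\partial H \times S^1$ for each hexagon $H$. Over an edge side it is a component of $\partial V \times [0,1]$, and over a corner side it is $\partial T \times [0,1]$.
\end{enumerate}

\subsection*{Dehn filling.} Call a slope on a boundary torus \emph{longitudinal} if it meets each face boundary on that torus once. Each torus has infinitely many longitudinal slopes. A longitudinal filling of type (I) or (II) amounts to cutting $T \times [0,1]$ or $V \times [0,1]$ along the middle level and regluing by a power of the Dehn twist about $m$ or $\sigma$. The filled piece is thus a product again. In type (I), its two marked curves become $a \times \{0\}$ and $b \times \{1\}$, where the algebraic intersection number $a \cdot b$ equals this power up to sign.

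\begin{proposition}
\label{prop:fill}
The tori of $M_0$ can be filled along longitudinal slopes so that:
\begin{enumerate}
\item the resulting closed manifold $M$ is hyperbolic;
\item every connected, orientable, essential surface in $M$ is isotopic into $M_0$;
\item $|a \cdot b| \geq 2$ for every corner that is not a middle corner.
\end{enumerate}
\end{proposition}

\begin{proof}
Fill one torus at a time. By Thurston's hyperbolic Dehn surgery theorem \cite{Thu80}, all but finitely many slopes on the current torus give a hyperbolic manifold. By Hatcher's theorem \cite{Hat82}, only finitely many slopes on this torus are realized by incompressible, $\partial$-incompressible surfaces whose entire boundary lies on it. Condition (3) excludes at most three more slopes. Choose any remaining longitudinal slope.

To check (2), isotope the surface to meet the last solid torus in as few meridian discs as possible. The part outside this solid torus is incompressible and $\partial$-incompressible, so there are no such discs. The surface is $\pi_1$-injective in the complement of the solid torus, and we repeat with the earlier fillings in reverse order.
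\end{proof}

Fix such a manifold $M$. From now on edge and corner pieces are the filled products $V \times [0,1]$ and $T \times [0,1]$. The solid torus of type (III) at the end $j$ of the edge $e$ contains an annulus $A_{e,j}$ with boundary $(a_j \cup a_j') \times \{j\}$. This annulus cuts it into two halves, which we add as collars to the two adjacent corner pieces. With this convention, $M$ is the union of the edge pieces, the corner pieces, and one solid torus $H \times S^1$ for each hexagon $H$.

\subsection*{Surfaces.} Let $\alpha \subseteq X^\circ$ be a $1$-manifold. Each point of $\alpha$ on an edge determines a level $V \times \{t\}$ of an edge piece. Each endpoint of $\alpha$ determines a level $T \times \{t\}$ of a corner piece. Each arc $\delta$ of $\alpha$ in a hexagon determines an annulus $\delta \times S^1$. The union of these levels and annuli is a closed surface $S(\alpha) \subseteq M$.

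Disjoint $1$-manifolds give disjoint surfaces. The surface $S(\alpha)$ is connected, or two-sided, exactly when $\alpha$ is. Moreover
\begin{equation}
\label{eq:chi}
\chi(S(\alpha)) = -2|\alpha| - \#\partial\alpha.
\end{equation}
A generic loop in $X^\circ$ can be \emph{lifted} to $M$: follow it in the solid tori $H \times S^1$, and run across a level of an edge piece each time it crosses an edge. The lift meets $S(\alpha)$ once for each point where the loop meets $\alpha$.

\section{Essential surfaces and carried curves}

\subsection*{Outline of this section.} We show that every connected, orientable, essential surface in $M$ comes from a carried curve. Conversely, carried curves that cross every edge give essential surfaces, and their weights are isotopy invariants. We finish by excluding non-orientable essential surfaces.

\subsection*{Standard position.} The first lemma is a version of Agol's description of surfaces in blocks \cite[Lemma 2.3]{Ago03}; we include a proof. A \emph{spine} of a block is a graph whose complement is a collar of the boundary.

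\begin{lemma}
\label{lem:spine}
Let $F$ be a properly embedded orientable surface in a block $B$ whose components are $\pi_1$-injective and are not spheres. Suppose every component of $\partial F$ is trivial in $\partial B$ or parallel to the core of an annulus of $B$. Then $F$ misses a spine of $B$.
\end{lemma}

\begin{proof}
The block is cut into balls by disjoint discs, each of which crosses the annuli three times and meets the faces in essential arcs. In an $A$-block take the four triangles of the tetrahedron. In an $S$-block take $a^* \times [0,1]$ and the analogous disc $b^* \times [0,1]$. Every annulus meets one of these discs.

Components of $F$ with a trivial boundary curve are boundary parallel discs and can be ignored. Move the rest of $\partial F$ to cores of annuli, so that it meets the discs minimally. We use induction on the number of these intersection points. Remove all circles of intersection of $F$ with the discs by an isotopy. If no arcs remain, then $F$ is closed and lies in a union of balls, so it is empty.

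Otherwise some arc of intersection cuts off a half-disc whose interior misses $F$ and whose boundary passes through at most one face. Indeed, if some arc has both ends on the same crossing of an annulus, take an innermost such arc. If not, any two of the three crossings of a disc are consecutive, and we take the arc closest to the face between two crossings that are joined.

Boundary compress $F$ along this half-disc. The new boundary curves lie in a neighborhood of a face or of an annulus, so they are trivial or parallel to cores. The number of intersection points has dropped, so the new surface misses a spine. We recover $F$ by attaching a band near $\partial B$, so $F$ also misses a spine.
\end{proof}

A \emph{book} in $M$ is a submanifold made of solid tori $D \times S^1$ and products $F \times [0,1]$, where $F$ is connected and orientable, $\partial F \neq \emptyset$, and $\chi(F) < 0$. The boundary of each disc $D$ contains disjoint arcs, its \emph{sides}, and the annuli $(\text{side}) \times S^1$ are identified with the components of the sets $\partial F \times [0,1]$.

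\begin{lemma}
\label{lem:book}
A connected, orientable, essential surface in $M$ that lies in a book is isotopic to a union of levels $F \times \{t\}$ and annuli $\delta \times S^1$, where each $\delta \subseteq D$ is an arc joining distinct sides.
\end{lemma}

\begin{proof}
The book is irreducible and its gluing annuli are incompressible. Minimize the intersection of the surface with these annuli. It is then cut into incompressible pieces bounded by cores. In $D \times S^1$ such pieces are annuli $\delta \times S^1$. In $F \times [0,1]$ they are levels or annuli parallel into $\partial F \times [0,1]$ \cite[Proposition 3.1]{Wal68}. By minimality no piece is parallel into a gluing annulus.
\end{proof}

\subsection*{From surfaces to curves.} We now use Lemma \ref{lem:compress} to determine how an essential surface can pass through the blocks.

\begin{proposition}
\label{prop:onto}
Every connected, orientable, essential surface $S \subseteq M$ is isotopic to $S(\alpha)$ for some carried curve $\alpha$.
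\end{proposition}

\begin{proof}
\emph{Step 1: $S$ is a union of pairs of pants and annuli.} By Proposition \ref{prop:fill} we may assume $S \subseteq M_0$. Isotope $S$ so that it meets the faces only in non-trivial circles. These are boundary parallel, since the faces are pairs of pants. Push them into a collar of $\partial M_0$, and regard this collar as part of the filling solid tori. Now $S$ misses the faces. After removing trivial circles, it meets the annuli of the blocks in cores. Cores are non-trivial in $\pi_1(M_0)$, so the intersection of $S$ with each block is $\pi_1$-injective in $S$, and hence in the block.

By Lemma \ref{lem:spine}, $S$ misses a spine of every block. It can therefore be isotoped into the book formed by the filling solid tori and thickenings of all the faces. By Lemma \ref{lem:book} it is a union of parallel copies of faces, which we call \emph{sheets}, and annuli $\delta \times S^1$.

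The gap between two consecutive sides of a disc $D$ corresponds to an annulus of a block. Say that $S$ \emph{follows} this annulus if some arc $\delta$ joins these two sides. In discs of types (II) and (III), the outermost such arc then joins the two sheets closest to the block. Connected unions of sheets and annuli are $\pi_1$-injective in $S$. Lemma \ref{lem:compress} thus gives two rules for these discs.
\begin{enumerate}
\item[(a)] $S$ does not follow the annulus joining the two rims of an $S$-block.
\item[(b)] $S$ does not follow two annuli of an $A$-block that are adjacent to a common face.
\end{enumerate}

\emph{Step 2: $S$ misses the ends of the pieces.} Consider the disc $D$ of type (III) at the end $j$ of an edge $e$, and write $p_i := p_i^j$. The arcs joining the two sides of $p_i$ to each other use up both feet of the sheets of $p_i$ closest to the adjacent $S$-block. Set these arcs and sheets aside, and let $n_i$ be the number of remaining sheets of $p_i$. Each remaining arc joins sides of different faces.

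Suppose $n_1,n_2,n_3 > 0$. The remaining arcs then have endpoints on all six sides. At least two of them are outermost, and these join consecutive sides across different gaps. So $S$ follows two of the three annuli between $p_1,p_2,p_3$, contrary to (b).

Therefore either no arcs remain, or all remaining arcs join the same two faces $p_i$ and $p_k$. In the second case the arcs are parallel, $n_i = n_k$, and $S$ follows the annulus between $p_i$ and $p_k$. Suppose $k = 3$. In the disc of type (II), rule (a) forces the rims of the sheets of $p_3$ to be joined to $r$. Then $S$ also follows the annulus between $p_3$ and $r$, contrary to (b). Hence $\{i,k\} = \{1,2\}$.

The complex $(V \times \{j\}) \cup A_{e,j}$ consists of a copy of $p_1$, a copy of $p_2$, and the product of $S^1$ with an $\mathsf{H}$-shaped graph in $D$. The graph is made of two disjoint arcs from the sides of $p_1$ to the sides of $p_2$, and a bar between them. For $i = 1,2$, place the copy of $p_i$ between the sheets set aside and the remaining sheets. By the description above, the graph can then be drawn disjoint from all the arcs of $S$. So $S$ can be isotoped off all these complexes.

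\emph{Step 3: $S$ comes from a carried curve.} The complement of a neighborhood of these complexes is the book formed by the solid tori $H \times S^1$ and slightly shortened edge and corner pieces. By Lemma \ref{lem:book}, $S$ is isotopic to $S(\alpha)$ for a connected, two-sided, normal $\alpha$.

Suppose an arc of $\alpha$ joins an edge side to an adjacent corner side. Let $p$ be the face along which the two pieces are glued at their common hexagon vertex. Then $S(\alpha)$ contains two parallel copies of $p$ joined along their rims. Doubling an essential arc of $p$ with both ends on the rim gives an essential curve of $S(\alpha)$ that is null-homotopic in $M$. This is impossible.

Suppose an arc of $\alpha$ joins two short sides. The two levels it connects are distinct, since otherwise $\alpha$ would be a one-sided closed curve. So $S(\alpha)$ contains a $\pi_1$-injective four-holed sphere homotopic to the surface of Lemma \ref{lem:compress}(1) in the piece of the middle corner. This is impossible too. Hence $\alpha$ is carried.
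\end{proof}

\subsection*{From curves to surfaces.} The next proposition is where condition (3) of Proposition \ref{prop:fill} is used.

\begin{proposition}
\label{prop:into}
Let $\alpha$ be a carried curve that crosses every edge. Then $S(\alpha)$ is essential. If $\alpha'$ is another such curve and $S(\alpha')$ is isotopic to $S(\alpha)$, then $w_e(\alpha') = w_e(\alpha)$ for every edge $e$.
\end{proposition}

\begin{proof}
Let $W$ be $M$ cut along $S(\alpha)$. In the piece of an edge $e$, consider the region between $V \times \{j\}$ and the nearest level of $S(\alpha)$. The vertical annuli over $\partial A_{e,j}$ cut it into two products over pairs of pants. Add these products to the adjacent corner pieces, lengthen the corner sides accordingly, and add the vertical annuli to $A_{e,j}$. Now $A_{e,j}$ is properly embedded in $W$.

The curve $\alpha$ cuts each hexagon $H$ into regions, each bounded by $n \geq 1$ arcs of $\alpha$ and $n$ segments of $\partial H$. Since $\alpha$ is carried and crosses every edge, $n = 1$ occurs only when the segment is the whole corner side of a non-middle corner. Let $\mathcal{A}$ consist of the annuli $A_{e,j}$ and the annuli $(\text{segment}) \times S^1$ of all regions with $n \geq 2$. Cutting $W$ along $\mathcal{A}$ gives handlebodies of three kinds:
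\begin{enumerate}
\item[(i)] solid tori with $n \geq 2$ longitudinal annuli of $\mathcal{A}$ in their boundary;
\item[(ii)] products $F \times [t,t']$, with $F = V$ or $T$, such that every component of $\partial F \times [t,t']$ belongs to $\mathcal{A}$;
\item[(iii)] pieces $T \times [0,1]$ of non-middle corners, whose only annuli from $\mathcal{A}$ are neighborhoods of $a \times \{0\}$ and $b \times \{1\}$.
\end{enumerate}

We claim that every essential disc in one of these handlebodies meets the cores of its annuli at least twice. This is clear in case (i). In case (ii), the cores of $\partial F \times [t,t']$ separate the boundary into two incompressible surfaces, and the claim follows. In case (iii), $a$ and $b$ are primitive classes in $H_1(T) = \mathbf{Z}^2$ with $|a \cdot b| \geq 2$. Intersection with a non-separating disc is a surjection $\mathbf{Z}^2 \to \mathbf{Z}$. If it vanishes on one of $a,b$, its value on the other is $\pm a \cdot b$. So such a disc meets the cores at least twice. A separating essential disc meets each core an even number of times. If it missed both, then $a$ and $b$ would lie in the summands of a splitting $\mathbf{Z} \oplus \mathbf{Z}$, giving $|a \cdot b| \leq 1$. This proves the claim.

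By the claim, the annuli of $\mathcal{A}$ are incompressible. Suppose there is a compressing disc for $\partial W$, or a $\partial$-compressing disc for an annulus of $\mathcal{A}$. Choose one meeting $\mathcal{A}$ minimally. It then meets $\mathcal{A}$ only in spanning arcs. The disc itself, or an outermost subdisc, is an essential disc in one of the handlebodies and meets the cores at most once. This contradicts the claim. Hence $S(\alpha)$ is essential, and the annuli of $\mathcal{A}$ are $\partial$-incompressible. Their doubles are then incompressible tori in the double of $W$. It follows that no spanning arc of an annulus of $\mathcal{A}$ is homotopic into $\partial W$ relative to its endpoints.

For an edge $e$, form a loop $\gamma_e \subseteq M$ by joining spanning arcs of the original annuli $A_{e,0}$ and $A_{e,1}$ with two arcs that cross $V \times [0,1]$ transversely to the levels. This loop does not depend on $\alpha$. The surface $S(\alpha)$ cuts it into $2w_e(\alpha)$ arcs, each properly homotopic in $W$ to a spanning arc of an annulus of $\mathcal{A}$. Consider the tree dual to the preimage of $S(\alpha)$ in the universal cover of $M$. A lift of $\gamma_e$ traces a path without backtracking in this tree, so $\gamma_e$ has translation length $2w_e(\alpha)$. This length depends only on the isotopy class of $S(\alpha)$.
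\end{proof}

\subsection*{Recasting.} Let $c_X(L)$ be the number of carried curves $\alpha$ with $|\alpha| \leq L$. Let $c_X^+(L)$ be the number of distinct weight vectors of those among them that cross every edge. By \eqref{eq:chi}, a carried curve gives a surface of genus $|\alpha| + 1$ or $|\alpha| + 2$. Propositions \ref{prop:onto} and \ref{prop:into} therefore yield the following bounds.

\begin{corollary}
\label{cor:recast}
For every $g \geq 2$,
\[
c_X^+(g-2) \leq \abar_M(g) \leq c_X(g).
\]
\end{corollary}

\subsection*{Non-orientable surfaces.} Being closed and hyperbolic, $M$ satisfies all hypotheses of Conjecture \ref{conj:DGR} except possibly the last one, which we now verify.

\begin{proposition}
\label{prop:orientable}
The manifold $M$ contains no closed non-orientable essential surface.
\end{proposition}

\begin{proof}
Otherwise some connected, orientable, essential surface bounds a twisted interval bundle $W$. By Proposition \ref{prop:onto} we may assume $\partial W = S(\alpha)$ for a carried curve $\alpha$. Lifting loops shows that $\alpha$ separates $X^\circ$. Let $Y$ be the side of $\alpha$ corresponding to $W$.

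If $\alpha$ is an arc, then $Y$ is not a disc. Indeed, the hexagons in the universal cover of $X^\circ$ form a tree, so a lift of a carried arc joins different boundary lines. The edges are essential arcs for the same reason.

If $\alpha$ is closed, all its crossings with edges have the same sign. An edge that crosses $\alpha$ thus has an endpoint on each side, and $Y$ contains a component of $\partial X^\circ$. Suppose $Y$ is an annulus. There is a middle corner on this boundary component, so one edge starts there and one edge ends there. Both must cross $\alpha$, which produces crossings of opposite signs. So $Y$ is not an annulus.

In both cases $Y$ contains a non-separating arc $\eta$ with endpoints on $\partial X^\circ$. A loop in $Y$ crossing $\eta$ once lifts to a loop in $W$ crossing the closed two-sided surface $S(\eta) \subseteq W$ once. But the square of every loop in $W$ is homotopic into $\partial W$, so this algebraic intersection number must be zero.
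\end{proof}

\section{Counting essential surfaces}

\subsection*{Outline of this section.} We define two track triangulations by diagrams. For each of them we reduce the count of carried curves to a count of connected curves in one row of squares. We then estimate these two counts and prove Theorem \ref{theo:main}.

\subsection*{Diagrams.} We describe a diagram by an equation $U = U'$ between two words. Take a rectangle, and divide its top and bottom into sides labeled from left to right by the letters of $U$ and $U'$. Collapse each vertical side to a point, called an \emph{extreme} vertex. Triangulate the resulting polygon in any way that uses the diagonal between the extreme vertices, and orient all edges from left to right. Every non-extreme vertex is then the middle corner of a triangle.

Sides with the same label are glued respecting orientations. Thus a top side and a bottom side are glued by a translation, and two top sides or two bottom sides by a glide reflection. In the cylinder diagrams of \cite{Ara22} the second kind of gluing is a rotation.

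Assign non-negative integer lengths to the letters so that $U$ and $U'$ have the same length. We denote a letter and its length by the same symbol. The rectangle becomes a row of unit squares, which we number from the left starting at $0$. The vertical segments through their centers form a carried $1$-manifold, whose weights on the sides are the given lengths. By \eqref{eq:switch}, every carried $1$-manifold with no endpoint in the polygon meets it in this way.

Let $X$ be glued from three polygons $P_1,P_2,P_3$. The outer polygons $P_1$ and $P_3$ have diagrams
\[
h\,u\,v = v\,u, \qquad k\,u'\,v' = v'\,u'.
\]
The central polygon $P_2$ has one of the two diagrams
\begin{align}
h\,x\,x\,t &= t\,k\,y\,y, \label{eq:klein}\\
x\,x\,y\,y\,z\,z &= h\,d\,k\,d. \label{eq:rauzy}
\end{align}
In both cases every letter occurs twice in total, so $X$ is a closed connected surface. Every extreme vertex is identified with a non-extreme one, through the letters $v$ and $v'$, the letter $t$ in \eqref{eq:klein}, and the letters $x$ and $z$ in \eqref{eq:rauzy}. So $X$ is a track triangulation.

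Consider the assignments of lengths at most $L$ to the letters of $P_2$, with $h = k = 1$, for which the vertical segments of $P_2$ join up into a single arc. Let $s(L)$ be their number, and let $s^+(L)$ be the number of those with all lengths positive.

\subsection*{Comparison.} The outer polygons contribute a factor $L^2$ each, but only to curves that end in them. This singles out the curves counted by $s(L)$.

\begin{proposition}
\label{prop:comparison}
For either choice of $P_2$ there is a constant $C > 0$ such that
\[
L^4 \cdot s^+(L/C) \preceq c_X^+(L), \qquad c_X(L) \preceq L^4 \cdot s(L) + L^5.
\]
\end{proposition}

\begin{proof}
Let $\alpha$ be a carried curve with $|\alpha| \leq L$. By \eqref{eq:switch}, its weights on the letters determine it up to boundedly many choices. Adding the switch conditions over $P_1$ shows that $w_h(\alpha)$ is at most the number of endpoints of $\alpha$ in $P_1$. The same holds for $k$ and $P_3$. In particular $w_h(\alpha) + w_k(\alpha) \leq 2$. Note that each of $h$ and $k$ separates $X^\circ$.

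Suppose $\alpha$ crosses both $h$ and $k$. Then it crosses each once and has no endpoint in $P_2$, and its part between the two crossings is a single arc. So there are at most $s(L)$ possibilities for its weights on $P_2$, and $O(L^4)$ possibilities for its weights on $u,v,u',v'$.

Suppose $\alpha$ misses $h$ or $k$. Then it misses one of the outer polygons, and there are $O(L^2)$ possibilities for its weights on the other. Besides $h$ and $k$, the polygon $P_2$ has at most four letters. Their weights satisfy a non-trivial linear equation up to a bounded error, which leaves $O(L^3)$ possibilities. This proves the upper bound.

For the lower bound, choose positive integers $u,v$ with $\gcd(u+1,v) = 1$ and set $h = 1$. Draw $u+v+1$ segments downward from the top of $P_1$. Let the first $v$ end on the side $v$ and the last $u$ end on the side $u$. The remaining one, segment number $v$, stops at the middle corner between these sides. For $i \neq v$, the gluings continue segment $i$ into segment $i+u+1$ modulo $u+v+1$. This rotation is a single cycle and takes $v$ to $0$. The segments therefore form one carried arc, which enters through $h$ and crosses every edge of $P_1$.

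Do the same in $P_3$, and use in $P_2$ any assignment counted by $s^+(L/C)$. The result is a carried curve $\alpha$ crossing every edge. If $u,v,u',v' \leq L/C$ and $C$ is large enough, then $|\alpha| \leq L$. Coprime pairs have positive density, so the lower bound follows.
\end{proof}

To estimate $s(L)$ we use a simple observation. A coloring of the components of the vertical $1$-manifold by two colors is the same as a solution of $U = U'$ in binary words of the prescribed lengths. So if there are $\nu$ components, there are $2^\nu$ solutions.

\subsection*{A logarithmic factor.} The diagram \eqref{eq:klein} is a cylinder with twist parameter $t$. Connectedness confines the twist to two residue classes modulo the circumference.

\begin{proposition}
\label{prop:klein}
For the diagram \eqref{eq:klein}, both $s(L)$ and $s^+(L)$ equal $L \log L + O(L)$.
\end{proposition}

\begin{proof}
The letters $x$ and $y$ have a common length $n$. The case $n = 0$ contributes $O(L)$, so let $n \geq 1$. Two words $Q,Q'$ of length $2n+1$ satisfy $Qt = tQ'$ exactly when the word $t$ is a prefix of $QQQ\cdots$ and $Q'$ is the cyclic shift of $Q$ by the length of $t$. Binary solutions of \eqref{eq:klein} thus correspond to functions $f \colon \mathbf{Z}/(2n+1) \to \{0,1\}$ such that
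\[
f(i) = f(i+n) \quad \text{for all } i \in \{1,\dots,n\} \cup \{t+1,\dots,t+n\}.
\]
The pairs $\{i,i+n\}$, for $i \in \mathbf{Z}/(2n+1)$, are the edges of one cycle of length $2n+1$. The conditions force $f$ to be constant exactly when they involve $2n$ distinct edges. This means that the two intervals are disjoint modulo $2n+1$, that is, $t \equiv n$ or $t \equiv n+1$. Hence both counts equal
\[
\sum_{1 \leq n \leq L} \left( \frac{2L}{2n+1} + O(1) \right) + O(L) = L \log L + O(L). \qedhere
\]
\end{proof}

\subsection*{A non-integer exponent.} For $i = 1,2,3$, let $R_i$ be the linear map of $\mathbf{Z}^3$ that replaces the $i$-th coordinate by the sum of all three. Let $\|\cdot\|$ be the $L^1$ norm. Let $\rho(L)$ be the number of finite words $R$ in $R_1,R_2,R_3$ with $\|R(1,1,1)\| \leq L$.

\begin{theorem}\cite{Bar98,GMR19}
\label{theo:GMR}
There are constants $c > 0$ and $\beta \in (2.430,2.477)$ such that $\rho(L)/L^\beta \to c$ as $L \to \infty$.
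\end{theorem}

This is the linear counting theorem of Gamburd, Magee, and Ronan \cite[\S 1]{GMR19} for $n = 4$ and $y = (1,1,1,3)$, combined with Baragar's bounds on $\beta$. In their formulation the coordinates are sorted after each step, and only two of the three maps are allowed at the first step. Since $(1,1,1)$ is symmetric, these conventions only change $c$.

The diagram \eqref{eq:rauzy} encodes the interval exchanges of Arnoux and Rauzy \cite{AR91}. The induction and the short periodic orbits in the next proof are known for these maps; see \cite[Proposition 3.1]{DHS20}. We check them directly for integer lengths.

\begin{proposition}
\label{prop:rauzy}
For the diagram \eqref{eq:rauzy}, $s(L) \asymp s^+(L) \asymp L^\beta$.
\end{proposition}

\begin{proof}
An assignment is a non-zero triple $(x,y,z)$, with $d = N-1$ for $N := x+y+z$. Gluing $h$ to $k$ closes up the arc between them and does not change the number $\nu(x,y,z)$ of components. After this gluing, the equation says that the word $xxyyzz$ is a square. Cyclic shifts and reversals of squares are squares, so $\nu$ is symmetric. Also $\nu(x,0,0) = x$. Assume that $x$ is the largest length.

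Suppose $x \geq y+z > 0$. In a binary solution we have $xxyyzz = (xq)(xq)$ for a word $q$ of length $y+z$, and hence $xyyzz = qxq$. So $x = qx'$ for some word $x'$, and the equation becomes $x'yyzz = qx'q$. This says that $x'x'yyzz = (x'q)(x'q)$. All steps are reversible, so
\begin{equation}
\label{eq:induction}
\nu(x,y,z) = \nu(x-y-z,y,z).
\end{equation}

Suppose $x < y+z$, so that $y,z \geq 1$. The top gluing moves a square under the first occurrence of a letter to the right by the length of that letter. The bottom gluing adds $N$ modulo $2N$. Applying the top gluing and then the bottom gluing, three times in a row, gives
\[
x-z \ \mapsto \ 3x+y \ \mapsto \ 2x \ \mapsto \ x-z,
\]
because these squares lie under the first occurrences of $x$, $z$, and $y$, respectively. So some component passes through at most six of the $2N$ squares. Hence $\nu = 1$ forces $(x,y,z) = (1,1,1)$. For this triple the component passes through the squares $0,1,4,5,2,3$, so indeed $\nu = 1$.

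Apply \eqref{eq:induction} as long as possible. We find that the triples with $\nu = 1$ are the basis vectors $e_i$, the vectors $R(e_i+e_j)$ with $i \neq j$, and the vectors $R(1,1,1)$, where $R$ runs over all words.

The vectors $R(1,1,1)$ give assignments with all lengths positive. They are pairwise distinct, because the position of the largest coordinate determines the last map applied. So $s^+(L) \geq \rho(L)$.

For the upper bound, let $(\ell_1,\ell_2,\ell_3)$ be the column sums of $R$. The column sums of $RR_1$ are $(\ell_1,\ell_1+\ell_2,\ell_1+\ell_3)$, and similarly for $R_2$ and $R_3$. By induction they always satisfy the triangle inequalities. Hence $\|R(1,1,1)\| \leq 2\|R(e_i+e_j)\|$, and
\[
s(L) \leq 3 + 3\rho(6L) + \rho(3L).
\]
The proposition now follows from Theorem \ref{theo:GMR}.
\end{proof}

\subsection*{Proof of the main result.} It remains to combine these estimates with the results of \S 3.

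\begin{proof}[Proof of Theorem \ref{theo:main}]
Let $M$ and $M'$ be the manifolds given by Proposition \ref{prop:fill} for the track triangulations with central diagrams \eqref{eq:klein} and \eqref{eq:rauzy}, respectively. They are closed, orientable, and hyperbolic. By Proposition \ref{prop:orientable} they contain no closed non-orientable essential surface. By Corollary \ref{cor:recast} and Proposition \ref{prop:comparison}, each of the two counting functions satisfies
\[
g^4 \cdot s^+\big((g-2)/C\big) \ \preceq \ \abar(g) \ \preceq \ g^4 \cdot s(g) + g^5.
\]
Proposition \ref{prop:klein} gives $\abar_M(g) \asymp g^5 \log g$, and Proposition \ref{prop:rauzy} gives $\abar_{M'}(g) \asymp g^{4+\beta}$.
\end{proof}

\subsection*{Further remarks.} Our manifolds have positive first Betti number, since non-separating arcs of $X^\circ$ give non-separating orientable surfaces. Theorem \ref{theo:main} therefore does not decide whether Conjecture \ref{conj:DGR} holds in the narrower class of homology spheres, or of knot exteriors in $S^3$. We have also determined only the orders of growth, and we do not address whether $\abar_M(g)/(g^5 \log g)$ and $\abar_{M'}(g)/g^{4+\beta}$ converge.

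\end{document}
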